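\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\Hk{\mathfrak{H}}
\def\Cm{\mathcal{C}}
\def\Hs{\mathcal{H}^{n-1}}
\def\cN{\mathcal{N}}
\def\HS{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\begin{document}
\title[Spectral sets in hyperbolic manifolds]{Orthogonal bases of eigenfunctions for domains in hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42C15, 58J50; Secondary 37A17, 58J51.}
\keywords{Spectral sets, Fuglede's problem, hyperbolic manifolds, Hecke operators, joinings, semiclassical measures.}

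\begin{abstract}
Iosevich, Lai, Liu and Wyman asked for which subsets $D$ of a closed Riemannian manifold $M$ the space $L^2(D)$ has an orthogonal basis of eigenfunctions of $M$. We answer this for every closed hyperbolic manifold, in every dimension, and every open set of finite perimeter. Such a basis exists exactly when it can be produced by a projection that is a finite linear combination of Hecke operators.

On a non-arithmetic manifold, $D$ must therefore be a multiple fundamental domain of a finite orbifold covering, and a proper $D$ exists if and only if the fundamental group is not a maximal lattice. Convex spectral domains are polytopes, and Fuglede's conjecture fails in both directions on hyperbolic surfaces. The proof combines measure rigidity for joinings of the geodesic flow with an analysis of operators commuting with the Laplacian at the scale of one wavelength.
\end{abstract}
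\maketitle

\section{Introduction}

\subsection{Background} A set $\Omega\subset\R^d$ is called \emph{spectral} if $L^2(\Omega)$ has an orthogonal basis of exponentials. Fuglede \cite{Fu} proved that fundamental domains of lattices are spectral, and conjectured that the spectral sets are the translational tiles. This is true for convex bodies \cite{IKT,LM}. In general it fails in both directions \cite{T,KM}, and a recent preprint \cite{Zh} gives planar counterexamples. A survey is given in \cite{Ko}.

On curved spaces exponentials are the wrong building blocks. Iosevich, Lai, Liu and Wyman \cite{ILLW} showed that the surface measure of the sphere does not even have a Fourier frame. They proposed to use eigenfunctions instead, and posed the following form of Fuglede's problem \cite[(Qu 3)]{ILLW}.

\medskip
{\bf (Qu):} Given a closed Riemannian manifold $M$, for which $D\subset M$ can one find eigenfunctions of the Laplacian of $M$ whose restrictions form an orthogonal basis of $L^2(D)$?
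\medskip

We call such sets \emph{spectral}. The eigenfunctions may be complex valued and may be chosen freely within each eigenspace; nothing is prescribed on $\partial D$. It is shown in \cite{ILLW} that a fundamental domain of a finite group of isometries is spectral. We know of no earlier converse on a manifold that is not flat. The Euclidean methods start from the fact that the product of two exponentials is an exponential, and this has no substitute. On a hyperbolic manifold there are also no formulas for the eigenfunctions, and the multiplicities of the eigenvalues are not understood.

\subsection{Main Results} Throughout, $M=\Gamma\backslash\HH^n$ is a closed connected hyperbolic manifold, $n\ge2$, and $\Delta\ge0$ is its Laplacian. Let $G$ be the full isometry group of $\HH^n$. The \emph{commensurator} $\Cm$ of $\Gamma$ is the countable group of those $\gamma\in G$ for which
\[
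M_\gamma=(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash\HH^n
\]
is compact. The maps $x\mapsto x$ and $x\mapsto\gamma x$ induce two finite coverings $\pi_1,\pi_2:M_\gamma\to M$. They define the \emph{Hecke operator}
\[
T_\gamma=\pi_{1*}\pi_2^*,\qquad T_\gamma u(x)=\sum_{g\in\Gamma\backslash\Gamma\gamma\Gamma}u(gx).
\]
It depends only on $\Gamma\gamma\Gamma$, commutes with $\Delta$, and has adjoint $T_{\gamma^{-1}}$. The finite linear combinations of the $T_\gamma$ form the \emph{Hecke algebra} $\Hk$.

By a \emph{domain} we mean a nonempty open set of finite perimeter, not necessarily connected. All Lipschitz domains are included. For $D\subset M$ we put $c=|D|/|M|$, and we write $p$ both for the indicator function of $D$ and for multiplication by it.

\begin{theorem}\label{main}
A domain $D\subset M$ is spectral if and only if there is an orthogonal projection $Q\in\Hk$ such that
\begin{equation}\label{TL}
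pQp=c\,p,\qquad QpQ=c\,Q .
\end{equation}
\end{theorem}

\begin{remark*}
The relations \eqref{TL} say that restriction to $D$ maps the range of $Q$ onto $L^2(D)$, and is a multiple of a unitary map. The examples in \cite{ILLW} are those in which $Q$ is the average over a finite group. We shall see that for a given $D$ only finitely many $T_\gamma$ can occur in $Q$. Thus spectrality is equivalent to the solvability of a finite system of quadratic equations.
\end{remark*}

By a theorem of Margulis \cite{Ma}, if $M$ is not arithmetic then $\Omega=\Gamma\backslash\Cm$ is a finite set. The group $\Cm$ acts on it on the right, and $M$ covers the orbifold $\Cm\backslash\HH^n$ with degree $\#\Omega$. For $x\in\HH^n$ put $D_x=\{\omega\in\Omega:\omega x\in D\}$.

\begin{theorem}\label{nonarith}
Let $M$ be non-arithmetic. A domain $D\subset M$ is spectral if and only if there is a $\Cm$-invariant subspace $W\subset\C^\Omega$ such that, for almost every $x$, the restriction map $W\to\C^{D_x}$ is a nonzero multiple of a unitary map. In that case $D$ meets almost every fibre of $M\to\Cm\backslash\HH^n$ in exactly $\dim W$ points.
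\end{theorem}

A domain is \emph{convex} if it is the injective image of a bounded open convex subset of $\HH^n$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] A non-arithmetic $M$ contains a spectral domain with $|D|<|M|$ if and only if $\Gamma$ is properly contained in a discrete subgroup of $G$.
\item[(b)] For every $M$, a spectral domain has $|D|/|M|\in\mathbb Q$, and a convex spectral domain is a polytope. In particular, no embedded ball is spectral.
\item[(c)] Some closed hyperbolic surface contains a spectral domain with $|D|/|M|=2/81$, which therefore does not tile. Some closed hyperbolic surface contains a domain that tiles it by a set of isometries and is not spectral.
\end{enumerate}
\end{corollary}

A generic hyperbolic surface of genus at least three has $\Cm=\Gamma$; see \cite{Gr}. For such manifolds we obtain much more than (a), in the spirit of the results of \cite{IR} on orthogonal exponentials for convex bodies.

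\begin{theorem}\label{density}
Suppose that $\Cm=\Gamma$, and let $D\subset M$ be a measurable set of finite perimeter with $0<|D|<|M|$. A family of eigenfunctions that are mutually orthogonal in $L^2(D)$ has only $o(\lambda^n)$ members with eigenvalue at most $\lambda^2$.
\end{theorem}

We do not treat sets of infinite perimeter, variable curvature, or the sphere.

\subsection{Two rigidity theorems} These results rest on two general theorems in which $D$ does not appear.

A \emph{patch} $\Sigma\subset M$ is a compact subset of an embedded $C^1$ hypersurface, which need not be connected or closed. We identify vectors with covectors. A set of nonzero vectors is \emph{transversal} to $\Sigma$ if none of its elements based on $\Sigma$ is tangent to the hypersurface. If a flow $\Phi_t$ acts on a space containing a set $Z$, we write $Z^\sharp=\bigcup_{|t|\le1}\Phi_tZ$. Finally, let
\[
\Lambda_\gamma=\{(d\pi_1v,d\pi_2v):v\in TM_\gamma\}\subset TM\times TM .
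\]
The first theorem says that two random geodesics can cross a hypersurface simultaneously only for an algebraic reason.

\begin{theorem}\label{joining}
Let $\nu$ be a probability measure on $SM\times SM$, invariant and ergodic under the diagonal geodesic flow, whose two marginals are Liouville measure. Let $Z$ be a compact set of pairs of unit vectors, both based on a patch $\Sigma$ and transversal to it. If $\nu(Z^\sharp)>0$, then $\nu$ is carried by $\Lambda_\gamma$ for some $\gamma\in\Cm$.
\end{theorem}

Let $h$ run through a sequence tending to $0$. For $\chi\in C_c^\infty(0,\infty)$ put $\chi_h=\chi(h\sqrt\Delta)$. A family $B=(B_h)$ of operators on $L^2(M)$ is \emph{admissible} if it is uniformly bounded and preserves every eigenspace. An admissible family is \emph{diffuse} if
\[
h^n\tr(B\chi_hT)\to0\qquad\text{for all }\chi\in C_c^\infty(0,\infty),\ T\in\Hk .
\]

\begin{theorem}\label{nonconc}
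Let $B$ be diffuse, let $\Sigma$ be a patch, and let $R>0$. Denote by $q$ the indicator function of the $Rh$-neighbourhood of $\Sigma$. Then, for every $\chi\in C_c^\infty(0,\infty)$,
\[
\|qB\chi_hq\|_{\HS}^2=o(h^{1-n}).
\]
\end{theorem}

The bound $O(h^{1-n})$ holds for every admissible family, and the identity attains it. To deduce Theorem \ref{main}, we take the projection $P$ onto the span of the basis and split it into a Hecke part and a diffuse part. Orthogonality on $D$ makes $PpP$ vanish between different frequencies. This is an identity in which only $\partial D$ contributes, at the order $h^{1-n}$. By Theorem \ref{nonconc} the diffuse part is invisible at that order, so the Hecke part must satisfy the identity on its own.

Several ideas are borrowed. Passing from entropy to unipotent invariance, and then to Ratner's theorems \cite{Ra1,Ra2}, is a standard way to classify joinings; see \cite{EL}. Here the simultaneous crossings play the role that a higher rank action plays there. Weak limits attached to Hecke operators were studied by Zelditch \cite{Ze}. The closest relatives of Theorem \ref{nonconc} are the quantum ergodic restriction theorems \cite{TZ,DZ}, which concern diagonal matrix elements. The measure in Lemma \ref{diag} is a two-microlocal measure in the spirit of \cite{FK,AM}. Identity \eqref{weak} below is a finite form of the weak tiling of \cite{LM}.

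Theorems \ref{joining} and \ref{nonconc} are proved in Sections 2 and 3. Section 4 contains the proofs of Theorems \ref{main} and \ref{density}, and Section 5 those of Theorem \ref{nonarith} and Corollary \ref{cor}.

\section{Proof of Theorem \ref{joining}}

Let $G^\circ$ be the identity component of $G$. It is a simple group, and each of its automorphisms is conjugation by an element of $G$. After lifting $\nu$ to a finite cover and taking an ergodic component, we may assume that $\Gamma\subset G^\circ$.

Then $\mathcal Y=\Gamma\backslash G^\circ$ is the bundle of oriented orthonormal frames. The frame flow is right multiplication by $A=\{a_t\}$. The stable horospherical group $N=\{\mathbf n(u):u\in\R^{n-1}\}$ satisfies $\mathbf n(u)a_t=a_t\mathbf n(e^{-t}u)$. Both groups act ergodically for Haar measure. On $\mathcal Y\times\mathcal Y$ we let $a_t$ act diagonally, and for $u=(u_1,u_2)$ we write $\mathbf n(u)=(\mathbf n(u_1),\mathbf n(u_2))$. We use the following two results.

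\medskip
\noindent{\bf (MT)} \cite[Theorem 9.7]{MT}. Let $m$ be a probability measure on $\mathcal Y\times\mathcal Y$ that is invariant and ergodic under $a_t$ for some $t>0$. Let $V\subset\R^{2n-2}$ be a subspace. Suppose there is a conull set $\Psi$ such that $z,z\mathbf n(u)\in\Psi$ implies $u\in V$. Then the entropy of $a_t$ is at most $t\dim V$, and equality implies that $m$ is $\mathbf n(V)$-invariant.

\medskip
\noindent{\bf (R)} \cite{Ra2}. An ergodic invariant probability measure for $\mathbf n(V)$ is the invariant measure on a closed orbit of a closed connected group containing $\mathbf n(V)$.
\medskip

Lift $\nu$ to $\mathcal Y\times\mathcal Y$ by completing both vectors to frames uniformly at random, and let $m$ be a typical ergodic component of the lift. It projects to $\nu$, and its marginals are Haar measure. Let $\widetilde Z$ be the preimage of $Z$, and put $\mathcal T(z)=\{t:za_t\in\widetilde Z\}$.

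\medskip
\noindent\emph{Step 1: a quadratic form.} The hypersurface is locally the zero set of a $C^1$ function. By compactness and transversality there is $\delta>0$ such that these functions have derivative bounded away from zero, for times in $[-10\delta,10\delta]$, along the geodesics issuing from $Z$. In particular $\mathcal T(z)$ is $10\delta$-separated. The set $E=\bigcup_{|s|<\delta}\widetilde Za_s$ has $m(E)>0$.

For a transversal frame $y=(v_0,\dots,v_{n-1})$ based at a point of $\Sigma$ with unit normal $\eta$, put
\[
\omega(y)=\big(\langle\eta,v_i\rangle/\langle\eta,v_0\rangle\big)_{i=1}^{n-1}.
\]
For $z=(y_1,y_2)\in\widetilde Z$ define the linear form $\ell_z(u)=\omega(y_1)\cdot u_1-\omega(y_2)\cdot u_2$. Extend $z\mapsto\ell_z$ to $E$ so that it is constant along the flow segments. The ergodic theorem gives, for almost every $z$ and all $u$,
\begin{equation}\label{form}
\frac1T\sum_{t\in\mathcal T(z)\cap[0,T]}\ell_{za_t}(u)^2\longrightarrow\mathfrak q(u):=\frac1{2\delta}\int_E\ell_{z'}(u)^2\,dm(z').
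\end{equation}
Let $V=\{u:\mathfrak q(u)=0\}$, which is a subspace.

For fixed $u_1\neq0$, the frames over $\Sigma$ with $\omega(y)\cdot u_1=0$ form a null set in each fibre. They therefore sweep out a Haar-null set under the flow. Since the first marginal of $m$ is Haar measure, $(u_1,0)\notin V$. Likewise $(0,u_2)\notin V$ for $u_2\ne0$. Hence both projections $V\to\R^{n-1}$ are injective.

\medskip
\noindent\emph{Step 2: unipotent invariance.} By Lusin's theorem there are compact sets $K_j$ with $m(K_j)\to1$ on which $1_E$ is continuous. Let $\Psi$ be the conull set of points that satisfy \eqref{form} and visit each $K_j$ with frequency $m(K_j)$.

Suppose that $z$ and $z'=z\mathbf n(u)$ belong to $\Psi$. Their orbits are forward asymptotic, so $1_E(za_t)=1_E(z'a_t)$ outside a set of times of density zero. Hence all but $o(T)$ of the times $t\in\mathcal T(z)\cap[0,T]$ have a partner $t'\in\mathcal T(z')$ with $|t'-t|<2\delta$.

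At time $t$, the $i$th frame of $z'$ is obtained from that of $z$ by applying $\mathbf n(e^{-t}u_i)$. Transversality first gives $t'-t=O(e^{-t})$. Expanding the defining function to first order then gives
\[
t'-t=-e^{-t}\,\omega(y_ia_t)\cdot u_i+o(e^{-t}),\qquad i=1,2,
\]
uniformly as $t\to\infty$. Subtracting, we find that $\ell_{za_t}(u)=o(1)$. By \eqref{form}, $u\in V$.

Choose $t>0$ for which $a_t$ is $m$-ergodic; this excludes only countably many values. The entropy of $a_t$ is at least $(n-1)t$, because Haar measure on $\mathcal Y$ is a factor. On the other hand $\dim V\le n-1$ by Step 1. So (MT) shows that $\dim V=n-1$ and that $m$ is $\mathbf n(V)$-invariant. Both projections of $V$ are now bijective.

\medskip
\noindent\emph{Step 3: classification.} Almost every $\mathbf n(V)$-ergodic component of $m$ has Haar marginals. By (R) it is the invariant measure on a closed orbit of a group that projects onto both factors $G^\circ$. By simplicity, this group is either $G^\circ\times G^\circ$ or the graph of an automorphism $g\mapsto k^{-1}gk$ with $k\in G$.

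In the second case $k$ normalizes $N$, so $k\in K_0AN$, where $K_0\cong O(n-1)$ centralizes $A$. The orbit has the form $\{(\Gamma g,\Gamma\gamma gk):g\in G^\circ\}$, and $\gamma\in\Cm$ because the orbit is compact. The element $k$ is determined by the component, and the flow replaces it by $a_{-t}ka_t$. By Poincar\'e recurrence, $k\in K_0A$ almost surely.

Thus almost all components are $A$-invariant, and by ergodicity $m$ is one of them. So either $\nu$ is the product measure, or it is the law of $(d\pi_1v,d\pi_2\Phi_\tau v)$, where $\tau\in\R$ and $v$ has Liouville distribution on $SM_\gamma$.

The product measure gives no mass to $Z^\sharp$, which has dimension at most $4n-3$. Suppose that $\tau\ne0$. Let $\Sigma_i\subset\HH^n$ be the preimage of $\pi_i^{-1}\Sigma$. Since $\nu(Z^\sharp)>0$, Fubini's theorem gives uncountably many $x\in\Sigma_1$ for which the sphere of radius $|\tau|$ about $x$ meets $\Sigma_2$ in positive $\Hs$-measure. This is impossible, because distinct spheres meet in null sets and $\Sigma_2$ has $\sigma$-finite measure. Hence $\tau=0$. \qed

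\section{Proof of Theorem \ref{nonconc}}

We use the semiclassical calculus as in \cite{Zw}. The quantization $\Op=\Op_h$ is chosen with kernels supported near the diagonal, so that operators lift to finite covers. Recall that the kernel of $\chi_h$ satisfies
\begin{equation}\label{kernel}
|\chi_h(x,y)|\le C_Jh^{-n}(1+d(x,y)/h)^{-J}\qquad\text{for all }J.
\end{equation}
Write $\Sigma(h)$ for the $Rh$-neighbourhood of $\Sigma$. For a patch we have
\begin{equation}\label{mink}
|\Sigma(h)|/h\to2R\,\Hs(\Sigma);
\end{equation}
see \cite[Section 2.13]{AFP}. On $L^2(M\times M)$ put
\[
L=h(\Delta_x-\Delta_y),\qquad \cN(u)=\|u\|+\|Lu\|,\qquad S(u)=h^{-1/2}\|u\|_{L^2(\Sigma(h)\times\Sigma(h))}.
\]
We identify $T^*(M\times M)$ with $T^*M\times T^*M$ after changing the sign of the second covector. The Hamiltonian field $X$ of $hL$ then generates the geodesic flow in both factors, with speeds $2|\xi|$ and $2|\eta|$. The word \emph{diagonal} refers to this identification. A subscript $x$ indicates that an operator acts in the first variable.

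The four lemmas below are proved after the theorem. We will also apply them on the covers $M_\gamma$.

\begin{lemma}\label{avg}
Let $B$ be admissible and $a\in C_c^\infty(T^*M\setminus0)$. Let $\bar a(s)$ be the Liouville mean of $a$ on $\{|\xi|=s\}$. Then $h^n\tr(B\Op(a))-h^n\tr(B\bar a_h)\to0$.
\end{lemma}

\begin{lemma}\label{trace}
If $a\in C_c^\infty(T^*M\setminus0)$ has support transversal to $\Sigma$, then $S(\Op(a)_xu)\le C\cN(u)$, with $C$ independent of $u$ and of small $h$.
\end{lemma}

\begin{lemma}\label{box}
Let $\mu$ be a finite invariant measure for a smooth flow with generator $X$. For every compact set $Z$ and $\epsilon>0$ there is a real $b\in C_c^\infty$, equal to $1$ near $Z$, with
\[
\int(b^2+|Xb|^2)\,d\mu\le C\mu(Z^\sharp)+\epsilon ,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{lemma}\label{diag}
Let $w=(w_h)$ be bounded in $L^2(M\times M)$ and satisfy the following conditions.
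\begin{enumerate}
\item[(i)] It is $O(h^\infty)$ microlocally outside a compact subset of $\{(v,v):v\ne0\}$. It has a semiclassical measure, which is absolutely continuous as a measure in $v\in T^*M$.
\item[(ii)] $\|Lw\|\to0$.
\item[(iii)] For every $b\in C_c^\infty(T^*M\setminus0)$, the inner product of $w$ with the kernel of $h^{n/2}\Op(b)$ tends to $0$.
\end{enumerate}
Let $\Pi$ be a compactly microlocalized pseudodifferential operator on $M\times M$ such that $K=\{v:(v,v)\in\mathrm{WF}_h(\Pi)\}$ is transversal to $\Sigma$. Then $S(\Pi w)\to0$.
\end{lemma}

\noindent{\bf Proof of Theorem \ref{nonconc}.} It suffices to obtain the conclusion along a subsequence of any given sequence, so we pass to subsequences freely. Let $k$ be the kernel of $h^{n/2}B\chi_h$. Then $Lk=0$, and we must show that $S(k)\to0$.

Since $B$ is bounded and commutes with $\chi_h$, the rows and columns of $k$ have bounded $L^2$ norms. Thus, for measurable $E\subset M$,
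\begin{equation}\label{rows}
\|k\|^2_{L^2(E\times M)}+\|k\|^2_{L^2(M\times E)}\le C|E| .
\end{equation}
For the same reason $\|\Op(b)_xk\|^2\le C\int|b|^2+o(1)$, and similarly in $y$. Hence the semiclassical measure $\nu$ of $k$ has absolutely continuous marginals. It is flow invariant and supported in $\{|\xi|=|\eta|\in\supp\chi\}$. By the ergodicity of the geodesic flow, almost every ergodic component of $\nu$ lives on one energy level and has Liouville marginals.

\medskip
\noindent\emph{Step 1: removing tangential directions.} Let $a$ be as in Lemma \ref{trace}, with $0\le a\le1$. Let $\Pi$ be the operator on kernels that corresponds to $F\mapsto\Op(a)F\Op(a)^*$. Its principal symbol is $a\otimes a$. The boundedness of $B$ gives
\[
S(k-\Pi k)^2\le Ch^{n-1}\|q(1-\Op(a))\chi_h\|_\HS^2+Ch^{n-1}\|q(1-\Op(a))\bar\chi_h\|_\HS^2 .
\]
By \eqref{mink}, the right side is at most
\[
C\sup_x\int_{T_x^*M}|(1-a)\chi(|\xi|)|^2\,d\xi+o(1),
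\]
which can be made arbitrarily small by the choice of $a$. So we fix $a$ and prove that $S(\Pi k)\to0$. Note that $\Pi k$ also satisfies \eqref{rows}, and that Lemma \ref{trace} gives $S(\Pi u)\le C\cN(u)$ for all $u$.

\medskip
\noindent\emph{Step 2: splitting the kernel.} Let $Z$ be the part of $\supp(a\otimes a)$ lying over $\Sigma\times\Sigma$. By Theorem \ref{joining}, applied to the ergodic components, $\nu(Z^\sharp\setminus\bigcup_\gamma\Lambda_\gamma)=0$. Given $\epsilon>0$, choose a finite set $\mathcal F$ of representatives of distinct double cosets such that
\begin{equation}\label{smallrest}
\nu\Big(Z^\sharp\setminus\bigcup_{\gamma\in\mathcal F}\Lambda_\gamma\Big)<\epsilon .
\end{equation}

Fix $\gamma\in\mathcal F$. Let $\pi=\pi_1\times\pi_2:M_\gamma\times M_\gamma\to M\times M$, let $k'=\pi^*k$, and let $\nu'$ be the pullback of $\nu$. Let $\kappa_\rho$ be a standard cutoff to the $2\rho$-neighbourhood of the diagonal in phase space, equal to $1$ on the $\rho$-neighbourhood, over a compact range of energies containing those of $\nu'$ in its interior. Since $X$ is tangent to the diagonal, $|X\kappa_\rho|\le C$ uniformly in $\rho$. Therefore
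\[
\limsup_{h\to0}\|L\Op(\kappa_\rho)k'\|^2\le C\nu'\{0<\operatorname{dist}(\cdot,\text{diagonal})\le2\rho\},
\]
and this tends to $0$ with $\rho$. Put $w_\gamma=\Op(\kappa_{\rho(h)})k'$, where $\rho(h)\to0$ slowly enough, and in particular $\rho(h)\ge1/|\log h|$. Then $w_\gamma$ satisfies (i) and (ii) of Lemma \ref{diag} on $M_\gamma$. Its semiclassical measure is the restriction of $\nu'$ to the diagonal.

It also satisfies (iii). Indeed, the kernel of $h^{n/2}\Op(b)$ is microlocalized on the diagonal, so we may replace $w_\gamma$ by $k'$ in the inner product. Now $k'$ is the kernel of $h^{n/2}B^\gamma\chi_h$, where $B^\gamma=\pi_1^*B\pi_{2*}$ is admissible on $M_\gamma$. For $\psi\in C_c^\infty(0,\infty)$ we have
\begin{equation}\label{lift}
\tr(B^\gamma\psi_h)=\tr(B\psi_hT_\gamma^*).
\end{equation}
So (iii) follows from Lemma \ref{avg} and the assumption that $B$ is diffuse.

A nontrivial isometry fixes only a null set of vectors. Hence, off a null set of $v$, the maps $v\mapsto(d\pi_1v,d\pi_2v)$, $\gamma\in\mathcal F$, are injective and have disjoint images. It follows that $\pi_*w_\gamma$ has semiclassical measure $\nu|_{\Lambda_\gamma}$, and that these measures are mutually singular. Moreover, for every test symbol $b$,
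\[
\langle\Op(b)k,\pi_*w_\gamma\rangle=\langle\pi^*\Op(b)k,w_\gamma\rangle\to\int_{\Lambda_\gamma}b\,d\nu .
\]
Consequently the remainder
\[
r=k-\sum_{\gamma\in\mathcal F}\pi_*w_\gamma
\]
has as its semiclassical measure the restriction $\nu_r$ of $\nu$ to the complement of $\bigcup_{\mathcal F}\Lambda_\gamma$. Also $\|Lr\|\to0$.

\medskip
\noindent\emph{Step 3: the remainder.} Apply Lemma \ref{box} to $\nu_r$ and $Z$. Since $b=1$ near $Z$, the function $\Pi(1-\Op(b))r$ is $O(h^\infty)$ near $\Sigma\times\Sigma$. By Step 1 and \eqref{smallrest},
\begin{equation}\label{rest}
\limsup S(\Pi r)^2\le C\limsup\cN(\Op(b)r)^2\le C\int(b^2+|Xb|^2)\,d\nu_r\le C\epsilon ,
\end{equation}
where $C$ does not depend on $\epsilon$.

\medskip
\noindent\emph{Step 4: the pieces near the $\Lambda_\gamma$.} For each $\gamma\in\mathcal F$, consider the open set of points of $M_\gamma$ whose distance to $\pi_1^{-1}\Sigma$ lies in $(0,\rho_0)$. Remove the $\pi_2$-images of these sets from $\Sigma$, and call the resulting patch $\Sigma^\circ$. For small $\rho_0$ we have $\Hs(\Sigma\setminus\Sigma^\circ)<\epsilon$. Let $S^\circ$ be defined like $S$, using $\Sigma^\circ$. By \eqref{rows} and \eqref{mink},
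\begin{equation}\label{shrink}
S(\Pi k)^2\le S^\circ(\Pi k)^2+C\epsilon+o(1).
\end{equation}

Let $\Pi'$ be the lift of $\Pi$ under $\pi$, so that $\Pi\pi_*w_\gamma=\pi_*\Pi'w_\gamma$. The function $\Pi'w_\gamma(x,y)$ is $O(h^\infty)$ for $d(x,y)>\rho_0/2$. A point of $\pi_2^{-1}\Sigma^\circ$ at distance less than $\rho_0$ from $\pi_1^{-1}\Sigma$ belongs to $\pi_1^{-1}\Sigma$. Hence, up to $O(h^\infty)$, the quantity $S^\circ(\Pi\pi_*w_\gamma)$ is bounded by a constant times $S(\Pi'w_\gamma)$, the latter formed on $M_\gamma$ with the patch $\pi_1^{-1}\Sigma$. This tends to $0$ by Lemma \ref{diag}.

Together with \eqref{rest} and \eqref{shrink}, this gives $\limsup S(\Pi k)^2\le C\epsilon$. As $\epsilon$ is arbitrary, the theorem follows. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{avg}.} Put $U_t=e^{-ith\Delta}$. Since $B$ commutes with $U_t$, Egorov's theorem allows us to replace $a$ by its flow average $a_T$ over $[0,T]$, with an error $o(1)$. Insert a frequency cutoff of rank $O(h^{-n})$ and apply the Cauchy--Schwarz inequality for the Hilbert--Schmidt norm. The difference in the lemma is then at most $C\|a_T-\bar a(|\xi|)\|_{L^2}+o(1)$. By the mean ergodic theorem this norm tends to $0$ as $T\to\infty$. \qed

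\medskip
\noindent{\bf Proof of Lemma \ref{trace}.} For $|t|\le t_0$ small, the kernel of $\Op(a)U_t\Op(a)^*$ is given in local coordinates, up to $O(h^\infty)$, by
\[
(2\pi h)^{-n}\int e^{i\varphi/h}\,b(t,x,y,\xi;h)\,d\xi,\qquad \varphi=(x-y)\cdot\xi-t|\xi|_x^2+O(t^2).
\]
The amplitude is supported where $(y,\xi)$ is close to $\supp a$. Short chords of $\Sigma$ are almost tangent, while $\supp a$ is transversal. So for $x,y\in\Sigma(h)$ we have
\[
|\nabla_\xi\varphi|\ge c_0(|x-y|+|t|)-Ch
\]
with $c_0>0$. The higher $\xi$-derivatives of $\varphi$ are $O(|t|)$. Integration by parts bounds the kernel by $Ch^{-n}(1+(|x-y|+|t|)/h)^{-n-2}$, and Schur's test gives
\[
\|q\Op(a)U_t\Op(a)^*q\|\le C(1+|t|/h)^{-2}.
\]
By the $TT^*$ argument, $\int_I\|q\Op(a)U_tf\|^2dt\le Ch\|f\|^2$ for $I=[0,t_0]$.

Now put $f(t)=(q\Op(a))_xe^{-itL}u$. Since $e^{-itL}=U_t\otimes U_{-t}$ and the second factor is unitary, the last estimate applied to $u$ and to $Lu$ yields
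\[
\|f(0)\|^2\le C\int_I(\|f\|^2+\|f'\|^2)\,dt\le Ch\,\cN(u)^2 . \qed
\]

\noindent{\bf Proof of Lemma \ref{box}.} Choose $0\le b_0\le1$ in $C_c^\infty$, equal to $1$ near $Z^\sharp$, with $\int b_0^2\,d\mu$ close to $\mu(Z^\sharp)$. Put $b=\int\phi(t)\,b_0\circ\Phi_t\,dt$, where $\phi\in C_c^\infty(-1,1)$ is fixed, nonnegative and has integral $1$. Then $b=1$ near $Z$. The invariance of $\mu$ bounds the $L^2(\mu)$ norms of $b$ and $Xb$ by a constant times that of $b_0$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{diag}.} Again we pass to subsequences freely.

\medskip
\noindent\emph{Step 1: the symbol of $w$.} Let $j$ be the Jacobian of the exponential map. Using a fixed cutoff to small $z$, define
\[
\sigma(x,\xi)=(2\pi h)^{-n/2}\int_{T_xM}w(x,\exp_xz)\,j(z)^{1/2}e^{i\xi\cdot z/h}\,dz .
\]
On families microlocalized on the diagonal, $w\mapsto\sigma$ is an isometry into $L^2(T^*M)$, up to $O(h^\infty)$. It is a semiclassical Fourier integral operator that takes the diagonal to the zero section of $T^*(T^*M)$.

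By (i), $\sigma$ is $O(h^\infty)$ outside a compact set. Moreover its frequencies are $o(1/h)$: for every $\epsilon>0$, its part with frequency above $\epsilon/h$ is $O(h^\infty)$. Consequently, a semiclassical pseudodifferential operator on $M\times M$ with principal symbol $b$ acts on $\sigma$ as multiplication by $b(v,v)$, up to $o(1)$ in $L^2$. By (iii), $\sigma$ tends weakly to $0$.

Let $\mu$ be the microlocal defect measure of $\sigma$ \cite{Ge}. It lives on the cosphere bundle of the manifold $T^*M$, whose points we write as $(v,\Theta)$. It is characterized by $\langle\mathcal P\sigma,\sigma\rangle\to\int b\,d\mu$ for all classical, $h$-independent pseudodifferential operators $\mathcal P$ of order $0$ with principal symbol $b$. Its projection to $T^*M$ is the semiclassical measure of $w$, and so is absolutely continuous.

\medskip
\noindent\emph{Step 2: invariance of $\mu$.} Transfer $L$ to $L^2(T^*M)$, where it is again symmetric. After cutoffs that change our families by $O(h^\infty)$, the operator $hL$ is a semiclassical pseudodifferential operator with compactly supported symbol $\ell+h\ell_0$. The function $\ell$ vanishes on the zero section, because $|\xi|^2-|\eta|^2$ vanishes on the diagonal. So, as an ordinary pseudodifferential operator, $L$ has the symbol
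\[
h^{-1}\ell(v,h\Theta)+\ell_0(v,h\Theta;h).
\]
The two terms are bounded in $S^1_{1,0}$ and $S^0_{1,0}$ respectively, uniformly in $h$.

Let $\ell_1$ be the linear part of $\ell$ along the zero section, and let $\widehat X$ be its Hamiltonian field. Up to a family bounded in order $-1$, the operator $i[L,\mathcal P]$ has symbol
\[
\{h^{-1}\ell(v,h\Theta),b\}=\widehat Xb+O(h|\Theta|).
\]
Since $\sigma$ tends to $0$ in $H^{-1}$ and has frequencies $o(1/h)$, we conclude that
\begin{equation}\label{comm}
i[L,\mathcal P]\sigma=\mathcal P'\sigma+o(1)\quad\text{in }L^2,
\end{equation}
where $\mathcal P'$ is a fixed operator with principal symbol $\widehat Xb$. In particular $[L,\mathcal P]$ is uniformly bounded. By (ii) we have $\langle[L,\mathcal P]\sigma,\sigma\rangle\to0$. Hence $\mu$ is invariant under the flow of $\widehat X$.

This flow is the linearization of the flow of $X$ on the normal bundle of the diagonal, that is, the derivative of the geodesic flow. So $(v,\Theta)$ may be regarded as a nonzero Jacobi field $J$ along the geodesic of $v$, up to positive scaling. The vector $J(0)\in T_xM$ records the displacement $z$. Up to sign, it is the component of $\Theta$ dual to $\xi$.

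\medskip
\noindent\emph{Step 3: tangential displacements are negligible.} Let $K'$ be a compact neighbourhood of $K$ that is still transversal to $\Sigma$. Let $\mathcal B$ be the compact set of $(v,\Theta)$ such that $v\in K'$ is based on $\Sigma$ and $J(0)$ is tangent to the hypersurface. The case $J(0)=0$ is included. We claim that $\mu(\mathcal B^\sharp)=0$.

In a parallel frame with first vector $v_0=v/|v|$,
\[
J(t)=(\alpha+\alpha't)v_0+e^{2|v|t}u_++e^{-2|v|t}u_-,\qquad u_\pm\perp v_0 .
\]
By Poincar\'e recurrence, $\mu$-almost everywhere $\alpha'=0$ and exactly one of $\alpha,u_+,u_-$ is nonzero. Fields of the first kind do not belong to $\mathcal B$, by transversality.

For each of the other two kinds, $\mu$ gives a measure on pairs $(v,u)$, where $u\perp v$ is a unit vector, which is invariant under parallel transport. Condition on $|v|$ and complete $(v_0,u)$ to a frame uniformly at random. We obtain an invariant measure on the frame bundle whose projection is Liouville measure. Its average over the structure group is Haar measure, which is ergodic on each connected component. Hence the measure itself is absolutely continuous. The frames over $\Sigma$ whose second vector is tangent sweep out a null set, and the claim follows.

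\medskip
\noindent\emph{Step 4: conclusion.} Let $\tilde\sigma$ be the transform of $\Pi w$. By Step 1 and (ii), both $\tilde\sigma$ and $L\tilde\sigma$ differ by $o(1)$ from fixed smooth multiples of $\sigma$. Choose $\theta\in C_c^\infty(\operatorname{int}K')$ equal to $1$ near $K$. Then $\tilde\sigma=\theta\tilde\sigma+O(h^\infty)$.

Given $\epsilon>0$, take $b$ from Lemma \ref{box} for $\mu$ and $\mathcal B$. Quantize it as an operator $\mathcal P$ that is microlocally the identity near $\mathcal B$. Take the kernel of $\mathcal P$ so close to the diagonal that $\mathcal P\theta\tilde\sigma$ is supported in $K'$. We treat $\mathcal P\theta\tilde\sigma$ and $(1-\mathcal P)\theta\tilde\sigma$ separately. Both have frequencies $o(1/h)$, so they are the transforms of kernels $w'$ and $w''$ microlocalized on the diagonal.

We have $w'=\Op(a')_xw'+O(h^\infty)$, where $a'=1$ near $K'$ and $\supp a'$ is transversal. The function $a'$ does not depend on $\epsilon$. Lemma \ref{trace} and \eqref{comm} give
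\[
\limsup S(w')^2\le C\limsup\cN(w')^2\le C\int(b^2+|\widehat Xb|^2)\,d\mu\le C\epsilon .
\]

Next, let $e_{x,Y}(x',\xi)=\delta_x(x')e^{iY\cdot\xi}$. Fourier inversion gives, for small $h|Y|$,
\[
|w''(x,\exp_xhY)|\le Ch^{-n/2}|\langle\tilde\sigma,f_{x,Y}\rangle|,\qquad f_{x,Y}=\theta(1-\mathcal P)^*e_{x,Y}.
\]
Suppose that $x$ and $\exp_xhY$ lie in $\Sigma(h)$ and are sufficiently close to each other. Then either $|Y|$ is bounded by a constant, or $Y$ is as close to a tangent direction as we please. The distribution $e_{x,Y}$ is a superposition of plane waves with frequencies $(\Xi,Y)$, $\Xi\in\R^n$. In both cases, the large frequencies among these lie in a small conic neighbourhood of $\mathcal B$. There, over points near $x$, the symbol of $\theta(1-\mathcal P)^*$ decreases rapidly. Over points away from $x$ we integrate by parts in $\Xi$.

It follows that on a fixed closed set of pairs $(x,Y)$ containing all those just described, $f_{x,Y}$ depends continuously on $(x,Y)$ in $L^2$, and
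\[
\|f_{x,Y}\|\le C(1+|Y|)^{-n}.
\]
Since $\tilde\sigma$ tends weakly to $0$, the products $\langle\tilde\sigma,f_{x,Y}\rangle$ tend to $0$ uniformly for bounded $Y$. Integrating over this set of pairs and using \eqref{mink}, we obtain
\[
S(w'')^2\le Ch^{-1}\int_{x\in\Sigma(h)}\int|\langle\tilde\sigma,f_{x,Y}\rangle|^2\,dY\,dx+O(h^\infty)\longrightarrow0 .
\]
Hence $\limsup S(\Pi w)^2\le C\epsilon$ for every $\epsilon>0$. \qed

\section{Proof of Theorems \ref{main} and \ref{density}}

Let $D$ have finite perimeter, and let $\{e_j\}$ be eigenfunctions, with $\Delta e_j=\lambda_j^2e_j$, that are orthonormal in $L^2(D)$. Let $P$ be the orthogonal projection in $L^2(M)$ onto their closed span. It is admissible. Orthogonality on $D$ implies that
\begin{equation}\label{orth}
\chi_hPpP\psi_h=0\qquad\text{whenever }\supp\chi\cap\supp\psi=\emptyset .
\end{equation}

Any sequence $h\to0$ has a subsequence along which, for all $\gamma\in\Cm$ and $\chi\in C_c^\infty(0,\infty)$,
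\begin{equation}\label{beta}
(2\pi h)^n\tr(P\chi_hT_\gamma^*)\to|M_\gamma|\int_{\R^n}\beta_\gamma(|\xi|)\chi(|\xi|)\,d\xi .
\end{equation}
Here $\beta_\gamma\in L^\infty(0,\infty)$ by Weyl's law, and $\beta_{\gamma^{-1}}=\overline{\beta_\gamma}$. We fix such a subsequence.

For $\gamma\notin\Gamma$ we have $\pi_1x\ne\pi_2x$ almost everywhere, so \eqref{kernel} gives $h^n\tr(\chi_hT_\gamma)\to0$. Multiplying out in $\Hk$, we deduce that
\begin{equation}\label{Torth}
(2\pi h)^n\tr(T_{\gamma'}\chi_hT_\gamma^*)\to
\begin{cases}|M_\gamma|\int_{\R^n}\chi(|\xi|)\,d\xi&\text{if }\Gamma\gamma'\Gamma=\Gamma\gamma\Gamma,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

We regard functions on $M$ as $\Gamma$-invariant functions on $\HH^n$. Every operator built from $p$ and $\Hk$ has the form
\[
u\mapsto\sum_{g\in\Gamma\backslash\Cm}f_g(x)\,u(gx),
\]
with finitely many nonzero \emph{coefficients} $f_g$. These are determined by the operator, because the points $\Gamma gx$ are distinct for almost every $x$. The elements of $\Hk$ have constant coefficients.

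We need three statements, whose proofs close the section.

\begin{lemma}\label{local}
Suppose that $D$ is open and that $\{e_j\}$ is complete in $L^2(D)$. Then $\beta_1=c$, and $\beta_\gamma=0$ whenever $\gamma\notin\Gamma$ and $pT_\gamma p\ne0$. Only finitely many double cosets satisfy $pT_\gamma p=0$.
\end{lemma}

\begin{lemma}\label{bdry}
Let $\chi,\psi\in C_c^\infty(0,\infty)$ have disjoint supports, and put $F=\chi_hp\,\psi_h$. If $B$ is diffuse and $B'$ is admissible, then $\tr(BFB'F^*)=o(h^{1-n})$.
\end{lemma}

\begin{proposition}\label{nojump}
Suppose that $\beta_\gamma=0$ outside a finite set $\mathcal F$ of double cosets, and put $P(s)=\sum_{\gamma\in\mathcal F}\beta_\gamma(s)T_\gamma$. Then
\[
P(s)\,p\,P(t)=c\,P(s)P(t)\qquad\text{for almost every }(s,t).
\]
\end{proposition}

\noindent{\bf Proof of Theorem \ref{main}.} Suppose first that $Q$ satisfies \eqref{TL}. Since $Q$ commutes with $\Delta$, its range has an orthonormal basis of eigenfunctions. For $u,u'$ in this range, $\langle pu,u'\rangle=\langle QpQu,u'\rangle=c\langle u,u'\rangle$. So the restrictions of these eigenfunctions to $D$ are nonzero and orthogonal. Every $f\in L^2(D)$ is the restriction of $c^{-1}Qpf$, so they are complete.

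Conversely, let $\{e_j\}$ be an orthonormal basis of $L^2(D)$. By Lemma \ref{local}, Proposition \ref{nojump} applies. The operator $Q=\int_1^2P(s)\,ds\in\Hk$ is self-adjoint. Lemma \ref{local} gives $pQp=cp$, and Proposition \ref{nojump} gives $QpQ=cQ^2$. Therefore
\[
cQ^2p=QpQp=cQp .
\]
An element of $\Hk$ that vanishes on $L^2(D)$ has all coefficients zero. Hence $Q^2=Q$, and \eqref{TL} holds. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{density}.} Now $\Hk$ consists of the scalars. Proposition \ref{nojump} says that $\beta_1(s)\beta_1(t)(p-c)=0$ for almost every $(s,t)$, so $\beta_1=0$. This holds for every subsequence as in \eqref{beta}. Hence $h^n\sum_j\chi(h\lambda_j)\to0$ as $h\to0$, for every $\chi\in C_c^\infty(0,\infty)$. By Weyl's law there are only $O(\epsilon^nh^{-n})$ frequencies below $\epsilon/h$, and the theorem follows. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{local}.} After a unitary change of basis within each eigenspace, the $e_j$ are also orthogonal in $L^2(M)$. Put $c_j=\|e_j\|_{L^2(M)}^{-2}$, which is the fraction of the mass of $e_j$ that lies in $D$. The quantum ergodicity theorem \cite[Chapter 15]{Zw} gives
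\[
\sum_{\lambda_j\le\lambda}|c_j-c|^2=o(\lambda^n).
\]
It applies to the observable $p$ by approximation in $L^2$, thanks to the local Weyl law.

Define a self-adjoint operator $\mathcal A$ on $L^2(D)$ by $\mathcal Ae_j=\lambda_je_j$. The operator $pP\chi_hp$ is diagonal in the same basis, with eigenvalues $c_j\chi(h\lambda_j)$. Thus
\begin{equation}\label{qe}
\|pP\chi_hp-c\,\chi(h\mathcal A)\|_\HS=o(h^{-n/2}).
\end{equation}

Let $b_1,b_2\in C_c^\infty(D)$. For small $|t|$ and smooth $f$, the function $\cos(t\sqrt\Delta)b_2f$ is supported in $D$. Its inner product with $e_j$ is $\cos(t\lambda_j)\langle b_2f,e_j\rangle$, so it equals $\cos(t\mathcal A)b_2f$. By Fourier inversion,
\begin{equation}\label{fps}
\|b_1(\chi(h\mathcal A)-\chi_h)b_2\|=O(h^\infty).
\end{equation}
Take $\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $\supp\chi$. Since $\psi_h$ has rank $O(h^{-n})$, \eqref{qe} and \eqref{fps} give
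\[
h^n\tr\big(b_1(P-c)\chi_hb_2\psi_hT_\gamma^*\big)\to0 .
\]
On $M_\gamma$ this trace equals $\tr\big((P-c)^\gamma\chi_h(b_2\circ\pi_2)\psi_h(b_1\circ\pi_1)\big)$, in the notation of \eqref{lift}. We evaluate its limit by Lemma \ref{avg}, \eqref{lift}, \eqref{beta} and \eqref{Torth}, and obtain
\[
\int_{M_\gamma}(b_1\circ\pi_1)(b_2\circ\pi_2)\cdot\int_{\R^n}\big(\beta_\gamma(|\xi|)-c\,1_\Gamma(\gamma)\big)\chi(|\xi|)\,d\xi=0 .
\]
If $pT_\gamma p\ne0$, the open set $\pi_1^{-1}D\cap\pi_2^{-1}D$ is nonempty, and we can make the first factor positive. This proves the first assertion.

The second assertion is a consequence of the equidistribution of Hecke correspondences (compare \cite{EO}). Put $\Gamma^\circ=\Gamma\cap G^\circ$. The image of $M_\gamma$ in $M\times M$ is the projection of a closed orbit in $(\Gamma^\circ\backslash G^\circ)^2$. The acting group is the graph of the identity of $G^\circ$, or of conjugation by a fixed reflection. Each of these two groups is a maximal connected subgroup of $G^\circ\times G^\circ$, is generated by unipotents, and is its own normalizer. By the theorem of Mozes and Shah \cite[Theorem 1.1]{MS}, every infinite sequence of distinct closed orbits of such a group equidistributes. Hence all but finitely many of the images meet the open set $D\times D$. \qed

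\medskip
\noindent{\bf Proof of Lemma \ref{bdry}.} Let $|\nabla p|$ be the perimeter measure of $D$. For a measurable set $E$ and small $r$, we have the standard $BV$ estimate
\[
\int_E\int_{d(x,z)<r}|p(x)-p(z)|\,dz\,dx\le Cr^{n+1}|\nabla p|(E_r),
\]
where $E_r$ is the $r$-neighbourhood of $E$. Since $\chi_h\psi_h=0$, we can write $F=[\chi_h,p]\psi_h=\chi_h[p,\psi_h]$. By \eqref{kernel} and a dyadic decomposition,
\begin{equation}\label{BV}
\|1_EF\|_\HS^2+\|F1_E\|_\HS^2\le Ch^{1-n}\sum_{j\ge0}2^{-j}|\nabla p|(E_{2^jh}).
\end{equation}
In particular $\|F\|_\HS^2\le Ch^{1-n}$.

Let $\epsilon>0$. By De Giorgi's structure theorem \cite[Chapter 3]{AFP}, there are finitely many disjoint compact subsets of $C^1$ hypersurfaces whose union $\Sigma$ satisfies $|\nabla p|(M\setminus\Sigma)<\epsilon$. This union is a patch. Take $R=1/\epsilon$ and $E=M\setminus\Sigma(h)$ in \eqref{BV}. It follows that $\|F-qFq\|_\HS^2\le C\epsilon h^{1-n}$.

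Choose $\tilde\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $\supp\chi$, so that $BF=B\tilde\chi_hF$. Replacing $F$ by $qFq$ in both places, we get
\[
|\tr(BFB'F^*)|\le C\epsilon^{1/2}h^{1-n}+\|qB\tilde\chi_hq\|_\HS\,\|FqB'qF^*\|_\HS .
\]
The last factor is $O(h^{(1-n)/2})$, because $F$ is also bounded in operator norm. The factor before it is $o(h^{(1-n)/2})$ by Theorem \ref{nonconc}. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{nojump}.} Fix $\chi,\psi$ with disjoint supports, and let $F=\chi_hp\,\psi_h$. Choose uniformly bounded functions $\beta^m_\gamma\in C_c^\infty(0,\infty)$ with $\beta_\gamma^m\to\beta_\gamma$ almost everywhere. Put
\[
P^m=\sum_{\gamma\in\mathcal F}(\beta^m_\gamma)_hT_\gamma,\qquad \mathcal E(m,h)=h^{n-1}\|P^mFP^m\|_\HS^2 .
\]

\noindent\emph{Step 1: removing the diffuse part.} We claim that
\begin{equation}\label{Elim}
\lim_{m\to\infty}\liminf_{h\to0}\mathcal E(m,h)=0 .
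\end{equation}
Otherwise there is $\epsilon>0$ such that the inner limit exceeds $\epsilon$ for infinitely many $m$. Let $m=m(h)$ tend to infinity through these values, and put $P'=P^{m(h)}$ and $B=P-P'$.

For fixed $m$, consider the traces that test whether
\[
P-P^m,\qquad (P^m)^*(P-P^m),\qquad (P-P^m)(P^m)^*
\]
are diffuse. By \eqref{beta} and \eqref{Torth}, each has a limit as $h\to0$. This limit is a finite sum of integrals of $\beta_\gamma-\beta^m_\gamma$ against uniformly bounded functions with fixed compact support. So it tends to $0$ as $m\to\infty$. Countably many tests suffice. Hence, if $m(h)$ grows slowly enough, then $P'^*B$ and $BP'^*$ are diffuse and $\mathcal E(m(h),h)>\epsilon$ for small $h$.

By \eqref{orth} we have $PFP=0$, that is, $P'FP'=-BFP-P'FB$. Taking the Hilbert--Schmidt inner product with $P'FP'$ gives
\[
\|P'FP'\|_\HS^2=-\tr\big((P'^*B)F(PP'^*)F^*\big)-\tr\big((BP'^*)F^*(P'^*P')F\big).
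\]
Both terms are $o(h^{1-n})$ by Lemma \ref{bdry}, since $F^*$ has the same form as $F$. This contradiction proves \eqref{Elim}.

\medskip
\noindent\emph{Step 2: blowing up at the boundary.} Let $f_g^{s,t}$ be the coefficients of $P(s)pP(t)$. They are linear combinations of finitely many functions $p(g_1x)$, with $g_1\in\Cm$. Let $\mathcal J\subset\HH^n$ be the union of the reduced boundaries of the corresponding sets. For $\Hs$-almost every $x\in\mathcal J$ there is a hyperplane in $T_x\HH^n$ with the following two properties.
\begin{itemize}
\item Each of these functions, blown up at $x$, converges in $L^1_{\rm loc}$ to a function that is constant on each side of the hyperplane.
\item The only nontrivial element of $\Cm$ that can fix $x$ is the reflection $\varrho$ in this hyperplane.
\end{itemize}
The first is De Giorgi's theorem. For the second, recall that $\Cm$ is countable. A nontrivial isometry other than a reflection fixes an $\Hs$-null set. A mirror is tangent to $\mathcal J$ at almost every point of their intersection.

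Fix such an $x$, and fix $g\in\Cm$. Let $j(s,t)$ be the jump of $f_g^{s,t}$ at $x$. Let $j'(s,t)$ be the jump of $f^{s,t}_{g\varrho}$ if $\varrho\in\Cm$, and $0$ otherwise. Define $j_m$ and $j_m'$ in the same way, using $\beta^m_\gamma$.

Use normal coordinates at $x$ in which the hyperplane is $\{Y_n=0\}$. Let $k_{m,h}(Y,Y')$ be $h^n$ times the kernel of $P^mFP^m=\chi_hP^mpP^m\psi_h$ at the point $(\exp_xhY,\ g\exp_xhY')$. The rescaled kernels of smooth functions of $h\sqrt\Delta$ converge to their Euclidean counterparts, and they are dominated by \eqref{kernel}. In the limit only the cosets of $g$ and $g\varrho$ contribute. The constant parts of the blown-up coefficients contribute nothing, because $\chi\psi=0$.

The Fourier transform of the Heaviside function is a multiple of $1/\alpha$ away from $0$. So, as $h\to0$, the function $k_{m,h}$ converges pointwise to a fixed nonzero multiple of
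\begin{equation}\label{blow}
\int e^{i(Y\cdot(\eta,\alpha)-Y'\cdot(\eta,\alpha'))}\chi(s)\psi(t)\Big(\frac{j_m(s,t)}{\alpha-\alpha'}+\frac{j'_m(s,t)}{\alpha+\alpha'}\Big)\,d\eta\,d\alpha\,d\alpha' .
\end{equation}
Here $\eta\in\R^{n-1}$, $s=|(\eta,\alpha)|$ and $t=|(\eta,\alpha')|$. The integrand is bounded and compactly supported, since $|\alpha\pm\alpha'|\ge|s-t|$. As $m\to\infty$, \eqref{blow} converges uniformly to the same integral with $j,j'$ in place of $j_m,j_m'$. Call this limit $k_x(Y,Y')$.

Let $\Sigma\subset\mathcal J$ be a compact subset of a $C^1$ hypersurface. Balls of radius $h$ meet it in measure $O(h^{n-1})$, so
\[
\int_\Sigma\iint_{|Y|,|Y'|<1}|k_{m,h}|^2\,dY\,dY'\,d\Hs(x)\le C\mathcal E(m,h).
\]
By Fatou's lemma and \eqref{Elim}, for almost every $x\in\mathcal J$ the function $k_x$ vanishes for $|Y|,|Y'|<1$. It is real analytic, so it vanishes identically. Therefore
\[
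\frac{j}{\alpha-\alpha'}+\frac{j'}{\alpha+\alpha'}=0
\]
almost everywhere on the set where $\chi(s)\psi(t)\ne0$. Replacing $\alpha'$ by $-\alpha'$ leaves $s$ and $t$ unchanged and gives a second equation. The two are independent when $\alpha\alpha'\ne0$. Hence $j(s,t)=0$ for almost every $(s,t)$ with $\chi(s)\psi(t)\neq0$.

\medskip
\noindent\emph{Step 3: conclusion.} Countably many pairs $\chi,\psi$ cover the set $\{s\ne t\}$. So for almost every $(s,t)$, all the jumps of all the $f_g^{s,t}$ vanish $\Hs$-almost everywhere. The distributional gradient of $f_g^{s,t}$ is carried by $\mathcal J$ and is given by these jumps. Hence $f_g^{s,t}$ is constant on $\HH^n$.

To find the constant, average over a finite cover of $M$ on which all the functions $p(g_1x)$ are defined. Each of them has mean $c$. So $f_g^{s,t}$ is the corresponding coefficient of $cP(s)P(t)$. \qed

\section{Proof of Theorem \ref{nonarith} and Corollary \ref{cor}}

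\noindent{\bf Proof of Theorem \ref{nonarith}.} Identify a function $u$ on $M$ with the vector-valued function $x\mapsto(u(\omega x))_{\omega\in\Omega}$ on a fundamental domain of $\Cm$. Then $\Hk$ becomes the algebra of constant matrices on $\C^\Omega$ that commute with $\Cm$. Its orthogonal projections correspond to the invariant subspaces $W$. At the point $x$, the operator $p$ acts as the coordinate projection onto $\C^{D_x}$.

Thus \eqref{TL} says that, for almost every $x$, the restriction map $W\to\C^{D_x}$ is $\sqrt c$ times a unitary map. Conversely, suppose that this map is some nonzero multiple of a unitary map for almost every $x$. Then $\#D_x=\dim W$, so $c=\dim W/\#\Omega$. By transitivity, all diagonal entries of the projection onto $W$ equal $\dim W/\#\Omega$. So the multiple has modulus $\sqrt c$, and Theorem \ref{main} applies. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.} (a) The group $\Cm$ is discrete, and it contains every discrete group that contains $\Gamma$. If $\Cm=\Gamma$, Theorem \ref{nonarith} forces $|D|=|M|$. Otherwise, let $D$ be the image of an open Dirichlet polyhedron of $\Cm$, and let $W$ be the space of constant vectors.

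\medskip
(b) Let $Q$ satisfy \eqref{TL}, with coefficients $Q_g$. The first relation shows that $Q_1=c$. It also shows that, if $g\notin\Gamma$ and $Q_g\ne0$, then $p(x)p(gx)=0$ almost everywhere. Comparing the coefficients of the identity in the second relation, we obtain
\begin{equation}\label{weak}
\sum_{g\in\Gamma\backslash\Cm}t_g\,p(gx)=1\quad\text{a.e.},\qquad t_g=|Q_g|^2/c^2 .
\end{equation}
The sum is finite. So \eqref{weak} is a finite linear system for the $t_g$ with integer coefficients, and it also has a rational solution $(t'_g)$. Averaging gives $c\sum t_g'=1$, so $c$ is rational.

Now let $D$ be the injective image of the open convex set $U\subset\HH^n$. By \eqref{weak}, almost all of $\HH^n\setminus U$ is covered by a locally finite family of isometric copies of $U$, each disjoint from $U$. Hence $\partial U$ is covered by the closures of finitely many of them. Each of these is separated from $U$ by a hyperplane. So $\partial U$ lies in finitely many supporting hyperplanes, and $U$ is a polytope.

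\medskip
(c) Let $A$ be a subset of a finite abelian group $\mathcal G$. Choose a closed orientable hyperbolic surface $M_0$ of large genus whose fundamental group is its own commensurator. Let $M\to M_0$ be a regular cover with group $\mathcal G$, so that $\Omega=\mathcal G$. Lift an open fundamental polygon of $M_0$ to a set $U\subset M$, and put $D=\bigcup_{a\in A}aU$.

Almost every $D_x$ is a translate of $A$, and the invariant subspaces of $\C^{\mathcal G}$ are spanned by characters. By Theorem \ref{nonarith}, $D$ is spectral if and only if $A$ is a spectral subset of $\mathcal G$. Tao \cite{T} found a spectral set of six elements in $\Z_3^5$. It gives a spectral domain with $|D|/|M|=6/243=2/81$. Kolountzakis and Matolcsi \cite{KM} found a tile of a finite abelian group that has no spectrum. It gives a domain that tiles $M$ by a subset of $\mathcal G$ and is not spectral. \qed

\begin{thebibliography}{ILLW}
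\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford Univ. Press, 2000.
\bibitem[AM]{AM} N. Anantharaman and F. Maci\`a, \emph{Semiclassical measures for the Schr\"odinger equation on the torus}, J. Eur. Math. Soc. 16 (2014), 1253--1288.
\bibitem[DZ]{DZ} S. Dyatlov and M. Zworski, \emph{Quantum ergodicity for restrictions to hypersurfaces}, arXiv:1204.0284.
\bibitem[EL]{EL} M. Einsiedler and E. Lindenstrauss, \emph{Joinings of higher-rank diagonalizable actions on locally homogeneous spaces}, Duke Math. J. 138 (2007), 203--232.
\bibitem[EO]{EO} A. Eskin and H. Oh, \emph{Ergodic theoretic proof of equidistribution of Hecke points}, Ergodic Theory Dynam. Systems 26 (2006), 163--167.
\bibitem[FK]{FK} C. Fermanian Kammerer, \emph{Mesures semi-classiques 2-microlocales}, C. R. Acad. Sci. Paris 331 (2000), 515--518.
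\bibitem[Fu]{Fu} B. Fuglede, \emph{Commuting self-adjoint partial differential operators and a group theoretic problem}, J. Funct. Anal. 16 (1974), 101--121.
\bibitem[Ge]{Ge} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991), 1761--1794.
\bibitem[Gr]{Gr} L. Greenberg, \emph{Maximal Fuchsian groups}, Bull. Amer. Math. Soc. 69 (1963), 569--573.
\bibitem[IKT]{IKT} A. Iosevich, N. Katz and T. Tao, \emph{The Fuglede spectral conjecture holds for convex planar domains}, Math. Res. Lett. 10 (2003), 559--569.
\bibitem[ILLW]{ILLW} A. Iosevich, C.-K. Lai, B. Liu and E. Wyman, \emph{Fourier frames for surface-carried measures}, arXiv:1905.07032.
\bibitem[IR]{IR} A. Iosevich and M. Rudnev, \emph{A combinatorial approach to orthogonal exponentials}, Int. Math. Res. Not. 2003, no. 50, 2671--2685.
\bibitem[Ko]{Ko} M. N. Kolountzakis, \emph{Orthogonal Fourier analysis on domains}, arXiv:2408.15361.
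\bibitem[KM]{KM} M. N. Kolountzakis and M. Matolcsi, \emph{Tiles with no spectra}, Forum Math. 18 (2006), 519--528.
\bibitem[LM]{LM} N. Lev and M. Matolcsi, \emph{The Fuglede conjecture for convex domains is true in all dimensions}, Acta Math. 228 (2022), 385--420.
\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[MT]{MT} G. A. Margulis and G. M. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994), 347--392.
\bibitem[MS]{MS} S. Mozes and N. Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995), 149--159.
\bibitem[Ra1]{Ra1} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983), 277--313.
\bibitem[Ra2]{Ra2} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991), 545--607.
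\bibitem[T]{T} T. Tao, \emph{Fuglede's conjecture is false in 5 and higher dimensions}, Math. Res. Lett. 11 (2004), 251--258.
\bibitem[TZ]{TZ} J. A. Toth and S. Zelditch, \emph{Quantum ergodic restriction theorems, II: manifolds without boundary}, arXiv:1104.4531.
\bibitem[Ze]{Ze} S. Zelditch, \emph{Matrix elements of Fourier integral operators}, arXiv:1308.1117.
\bibitem[Zh]{Zh} T. Zhang, \emph{Both directions of Fuglede's conjecture fail in dimension two}, arXiv:2607.15632.
\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{document}
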